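\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sN}{\mathsf N}
\newcommand{\bR}{\mathbf R}
\newcommand{\ex}{e^{\xi\cdot x}}
\DeclareMathOperator{\ad}{ad}
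\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Hearing a Riemannian manifold from the bottom\\ of a potential well}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the low-lying semiclassical spectrum of
$-\frac{\hbar^2}{2}\Delta_g+V$ generically determines the metric together with
the potential. For every closed real-analytic Riemannian manifold $(M,g)$ and a
generic analytic $V$, the asymptotic expansions of the eigenvalues determine
$(M,g,V)$ up to isometry among all analytic triples, of any dimension and
topology. The same holds for every analytic potential with a unique,
nondegenerate global minimum and a generic analytic metric. In the smooth
category the Taylor series of $g$ and $V$ at the minimum are determined. No
symmetry is required.
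\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a Riemannian manifold and let $V$ be a potential with a unique,
nondegenerate global minimum. As $\hbar\to0$, each eigenvalue of
\begin{equation}\label{eq:P}
P_\hbar=-\frac{\hbar^2}{2}\Delta_g+V
\end{equation}
has an asymptotic expansion. When the frequencies at the minimum are rationally
independent, these expansions carry the same information as the quantum Birkhoff
normal form \cite{CVN,GPU,CdV}. The inverse problem at the bottom of a well asks
how much of the operator can be recovered from them.

Most of what is known concerns the Euclidean metric. Guillemin and Uribe
\cite{GU} recovered the Taylor series of a potential that is even in each
variable. Hezari \cite{Hez} weakened the symmetry assumption. In dimension one it
is enough to assume that the cubic term is nonzero \cite{CdVG,Hez}. Colin de
Verdi\`ere and Guillemin asked whether this persists in higher dimensions, and
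expected a negative answer \cite{CdVG}. In dimension two, after results with one
reflection symmetry by Wang \cite{Wang} and Wei \cite{Wei1}, Wei \cite{Wei2} has
recently shown that a generic potential on the Euclidean plane is determined.

The metric has been part of the given data throughout. The Riemannian theorem of
\cite[Section 4]{GU} assumes that $g$ is known and that both $g$ and $V$ are
symmetric. H\'eriveaux and Paul \cite{HP} recover general Hamiltonians, but they
use matrix elements of observables in addition to the spectrum. The difficulty
with an unknown metric is that the normal form is invariant under canonical
transformations. One has to find out from it which functions on phase space are
the functions of position. We show that this can generically be done, in every
dimension.

\subsection{Main results}

We use the following terms.
\begin{itemize}
\item A \textbf{well} is a triple $(M,g,V)$ with $V$ smooth and real. Either
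$(M,g)$ is a closed connected Riemannian manifold, or it is a Euclidean space and
$V$ attains a minimum smaller than $\liminf_{|x|\to\infty}V$. We write
$n=\dim M$, and $E_1(\hbar)\le E_2(\hbar)\le\cdots$ for the min-max values of
\eqref{eq:P}.

\item Two wells are \textbf{isospectral} if
$E_j(\hbar)-E_j'(\hbar)=O(\hbar^\infty)$ for each fixed $j$.

\item A well is \textbf{simple} if $V$ attains its minimum at a single point $o$,
the eigenvalues of the Hessian there are $\omega_1^2,\dots,\omega_n^2$ with
$\omega_1,\dots,\omega_n>0$ rationally independent, and no formal diffeomorphism
of $(M,o)$ other than the identity preserves the Taylor series of both $g$ and
$V$.
\end{itemize}
Choose a chart centered at $o$. Let $t_V(d)$ be the transcendence degree of the
Taylor coefficients of $V$ of order $\le d$ over the field generated by all
Taylor coefficients of $g$. Let $t_g(d)$ be the transcendence degree of the
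Taylor coefficients of $g_{11}$ of order $\le d$ over the field generated by all
Taylor coefficients of $V$ and of the ratios $g_{kl}/g_{11}$. The largest
possible growth of either function is $d^n/n!$.

\begin{definition}\label{def:generic}
A well is \textbf{generic} if it is simple and, in some chart, at least one of
$t_V(d)$ and $t_g(d)$ is not $O(d^{n-1})$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $(M,g,V)$ be a generic well and let $(M',g',V')$ be any well isospectral to
it. Then $\dim M'=\dim M$, the potential $V'$ attains its minimum at a single
point $o'$, and a formal diffeomorphism $(M,o)\to(M',o')$ identifies the Taylor
series of $(g,V)$ with those of $(g',V')$. If both wells are real-analytic, there
is an isometry $\psi:(M,g)\to(M',g')$ with $V'\circ\psi=V$.
\end{theorem}

The next theorem justifies the word generic. Let $M$ be closed and connected.
Call a Fr\'echet space of functions, or of symmetric $2$-tensors, on $M$
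\textbf{admissible} if it is continuously included in the space of smooth ones
and contains the pullbacks of all polynomial ones under some embedding of $M$ in
a Euclidean space. The space of all smooth functions or tensors is admissible. If
$M$ is analytic, so is the Banach space of those with a bounded holomorphic
extension to a fixed small complex neighborhood of $M$.

\begin{theorem}\label{thm:residual}
Let $M$ be closed and connected.
\begin{itemize}
\item[(i)] For every metric $g$, the potentials $V$ for which $(M,g,V)$ is generic
form a residual subset of any admissible space of functions.
\item[(ii)] For every $V$ with a unique, nondegenerate global minimum, the metrics
$g$ for which $(M,g,V)$ is generic form a residual subset of the metrics in any
admissible space of tensors.
\end{itemize}
\end{theorem}

Thus every closed analytic Riemannian manifold, including its topology, is
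determined by the low-lying spectrum of a generic analytic potential on it. The
potential need not be known. Three points about the proof and its reach deserve
mention.

\subsubsection*{From isospectrality to energy shifts}

The coefficients of the normal form are rational functions of the Taylor
coefficients of the symbol. We apply derivations of the field $\R$ to the
equality of two normal forms. The outcome is that, for many perturbations of the
first operator, the first-order shifts of all eigenvalues can be reproduced by
perturbing the second operator. Proving generic uniqueness by comparing tangent
spaces is an idea from the study of secant varieties, see \cite{CC}.

\subsubsection*{What the energy shifts remember}

The Fourier transforms of the position densities of the eigenfunctions satisfy a
differential equation in $\hbar$ (Proposition \ref{prop:rho}). Its principal
symbol determines the canonical transformation to normal form, and hence the
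functions of position. Solutions of such equations with different principal
symbols are linearly independent over a ring of microdifferential operators, much
as exponentials with different exponents are independent over polynomials. A
dimension count turns this into Theorem \ref{thm:formal}, which applies to
time-reversal symmetric differential operators of any order. The equation is
derived from hypervirial identities, a classical tool of perturbation theory
\cite{Hir,SD}.

\subsubsection*{Scope}

Theorem \ref{thm:main} is a uniqueness theorem and gives no reconstruction
procedure. It uses the whole normal form, and its hypothesis involves the whole
Taylor series. In the Euclidean plane, \cite{Wei2} needs only five layers of the
normal form and a condition on a finite jet. We do not treat resonant frequencies
or magnetic fields. The global conclusion needs analyticity, because the data
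depend only on Taylor series at the minimum.

\subsection{Organization of the paper}

Section \ref{sec:prelim} sets up the normal form and the rings of operators that
we use. Section \ref{sec:shifts} expresses all first-order energy shifts through
one microdifferential operator. Section \ref{sec:compare} compares these operators
for two Hamiltonians with the same normal form. These three sections are purely
algebraic. Theorems \ref{thm:main} and \ref{thm:residual} are proved in Section
\ref{sec:return}.

\begin{convention}\leavevmode
\begin{itemize}
\item $\N$ contains $0$, and $e_1,\dots,e_n$ is the standard basis of $\Z^n$. For
$\mu\in\Z^n$ we put $|\mu|=\sum\mu_k$, which may be negative.
\item The variables $x_k,p_k,\hbar,\xi_k$ have \textbf{weights} $1,1,2,-1$. The
word degree always means the ordinary degree of a polynomial. Infinite sums
converge in the sense that the weights of their terms tend to $+\infty$.
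\item The group $G=\{\pm1\}^n$ acts by
$(x_k,p_k,\xi_k)\mapsto\sigma_k(x_k,p_k,\xi_k)$. We write the action as
$F\mapsto F^\sigma$.
\item $\cP=\C[\xi_1^2,\dots,\xi_n^2]$, and $\cP_d\subset\cP$ consists of the
polynomials of degree $\le d$ in $\xi$. We put
\[
\nu(d)=\dim\cP_d=\frac{d^n}{2^n\,n!}+O(d^{n-1}).
\]
\end{itemize}
\end{convention}

\section{Algebraic Preliminaries}\label{sec:prelim}

\subsection{Moyal product and normal form}

Let $\cW=\C[[x,p,\hbar]]$, with the Moyal product
\begin{equation}\label{eq:moyal}
F\star F'=F\exp\Big(\frac{i\hbar}{2}\sum_k\big(
\overleftarrow{\partial}_{x_k}\overrightarrow{\partial}_{p_k}
-\overleftarrow{\partial}_{p_k}\overrightarrow{\partial}_{x_k}\big)\Big)F',
\qquad
\ad_FF'=\frac i\hbar(F\star F'-F'\star F).
\end{equation}
The product respects weights, and $p\mapsto-p$ is an anti-automorphism. Hence
$\ad_F$ preserves parity in $p$ when $F$ is odd in $p$, and reverses it when $F$
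is even. If $F$ is real, $\ad_F$ preserves real series.

The symbols of differential operators form the subalgebra
$\cV=\C[[x]][p,\hbar]$. Let $\cV_q\subset\cV$ consist of the elements of total
degree $\le q$ in $(p,\hbar)$. Then $\cV_q\star\cV_{q'}\subset\cV_{q+q'}$.

Put $I_k=(x_k^2+p_k^2)/2$. The derivations
$\ad_{I_k}=p_k\partial_{x_k}-x_k\partial_{p_k}$ generate an action of the
$n$-torus on $(\cW,\star)$. Its invariants form the commutative subalgebra
$\C[[I,\hbar]]$. Averaging over the torus gives a projection
$\Av:\cW\to\C[[I,\hbar]]$, which is a bimodule map over this subalgebra.

\begin{definition}
A \textbf{Hamiltonian} is a real element $H\in\cV$ that is even in $p$ and has the
form
\[
H=\sum_k\omega_kI_k+(\text{terms of weight}\ge3),
\]
with $\omega_1,\dots,\omega_n$ rationally independent. Its principal symbol is
$H_0=H|_{\hbar=0}$. Formal diffeomorphisms of $(\R^n,0)$ act on principal symbols
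by cotangent lift. Two Hamiltonians are \textbf{equivalent} if their principal
symbols lie in one orbit. We call $H$ \textbf{asymmetric} if the stabilizer of
$H_0$ is trivial.
\end{definition}

For every Hamiltonian there is a real $S\in\cW$, odd in $p$ and of weight $\ge3$,
such that the automorphism $U=\exp(\ad_S)$ satisfies
\[
B:=UH\in\C[[I,\hbar]].
\]
This is the usual construction of the \textbf{normal form} $B$, see \cite{CVN}.
Indeed, adding a term $S_d$ of weight $d$ to $S$ changes the weight $d$ part of
$UH$ by $-\sum\omega_k\ad_{I_k}S_d$ and leaves lower weights alone. The operator
$\sum\omega_k\ad_{I_k}$ is invertible on $\ker\Av$ and reverses parity in $p$. So
the non-invariant terms of $UH$, which are even, are removed successively by odd
terms $S_d$. We fix such a $U$ and define the \textbf{energy shift map}
\[
\Pi=\Av\circ\,U:\cW\to\C[[I,\hbar]].
\]

Let $\mathfrak d$ be an additive operator on $\cW$ that acts weight by weight, and
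suppose that $[\mathfrak d,\ad_S]=\ad_{\dot S}$. Expanding in iterated commutators
gives
\begin{equation}\label{eq:conj}
U^{-1}\mathfrak d\,U=\mathfrak d+\ad_Y,\qquad
Y=\sum_{l\ge0}\frac{(-\ad_S)^l\dot S}{(l+1)!}.
\end{equation}

\begin{lemma}\label{lem:derivation}
Let $D$ be a derivation of the field $\R$. Extend it to $\C$, and apply it to
elements of $\cW$ coefficient by coefficient. Then $DB=\Pi(DH)$.
\end{lemma}

\begin{proof}
The structure constants of $\star$ lie in $\Q(i)$, so $[D,\ad_S]=\ad_{DS}$. By
\eqref{eq:conj},
\[
DB=U(DH+\ad_YH)=U(DH)+\ad_{UY}B.
\]
Apply $\Av$. It fixes $DB$, and $\Av(\ad_{UY}B)=\ad_{\Av(UY)}B=0$.
\end{proof}

\subsection{The dilation generator}

The operator $\sN=x\cdot\partial_x+p\cdot\partial_p+2\hbar\partial_\hbar$
multiplies each monomial by its weight. It satisfies
$[\sN,\ad_S]=\ad_{(\sN-2)S}$. By \eqref{eq:conj},
\begin{equation}\label{eq:K}
U^{-1}\sN\,U=\sN+\ad_K,
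\end{equation}
where $K$ is odd in $p$ and has weight $\ge3$. Put $K_0=K|_{\hbar=0}$. Objects
attached to a second Hamiltonian $H'$ will carry a prime.

\begin{lemma}\label{lem:Kdetermines}
Suppose that $B=B'$, and that $K_0=(K_0')^\sigma$ for some $\sigma\in G$. Then
$H_0=(H_0')^\sigma$.
\end{lemma}

\begin{proof}
Replace $(H',S')$ by its image under $\sigma$. This does not change $B'$, so we may
assume $\sigma=1$. Let $u,u'$ be the automorphisms of the commutative algebra
$\C[[x,p]]$ induced by $U,U'$. By \eqref{eq:K}, $u^{-1}\sN u=u'^{-1}\sN u'$. Thus
$u'u^{-1}$ commutes with $\sN$, and so maps linear functions to linear functions.
It is tangent to the identity, hence equal to the identity. Therefore
$H_0=u^{-1}(B|_{\hbar=0})=H_0'$.
\end{proof}

We call $(H,U)$ \textbf{straight} if every monomial of $K_0$ has degree $\ge3$ in
$p$. This can be arranged by a change of coordinates.

\begin{lemma}\label{lem:straight}
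There is an automorphism $\Phi$ of $(\cW,\star)$ that preserves each $\cV_q$ and
acts on $\C[[x]]$ by a real formal diffeomorphism, such that $\Phi H$ is a
Hamiltonian equivalent to $H$ and $(\Phi H,U\Phi^{-1})$ is straight.
\end{lemma}

\begin{proof}
Let $v(x)\cdot p$ be the part of $S|_{\hbar=0}$ that is linear in $p$, and put
$\Phi=\exp(\ad_{v\cdot p})$. It preserves $\cV_q$ and parity in $p$. It acts on
$\C[[x]]$ as $\exp(v\cdot\partial_x)$, and modulo $\hbar$ it is the cotangent lift
of this formal diffeomorphism. By the Campbell--Hausdorff formula,
$U\Phi^{-1}=\exp(\ad_{\tilde S})$ with $\tilde S$ real, odd in $p$ and of weight
$\ge3$.

For $F$ odd in $p$, the operator $\ad_F$ preserves the commutative ideal
$(p,\hbar)$. On the quotient $\C[[x]]$ it induces the vector field given by the
part of $F|_{\hbar=0}$ linear in $p$. Hence $U\Phi^{-1}$ induces the identity on
$\C[[x]]$. By \eqref{eq:K}, the new generator $\tilde K$ induces the zero vector
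field. So $\tilde K_0$ is odd in $p$ and has no linear term.
\end{proof}

\subsection{Microdifferential operators}

Let $\cE$ be the space of series
\[
\sum c_{j\mu\alpha}\,\hbar^j\xi^\mu x^\alpha,\qquad
j\in\N,\quad \mu\in\Z^n,\quad \alpha\in\N^n,
\]
that have finitely many terms of weight $2j-|\mu|+|\alpha|\le d$ for each $d$. We
make $\cE$ a ring by reading $x_k$ as $\partial/\partial\xi_k$. It is a domain,
because terms of lowest weight are multiplied as differential operators with
coefficients in $\C[\hbar,\xi^{\pm1}]$. It acts on the space $\cM$ of series
$\sum c_{j\mu}\hbar^j\xi^\mu$ with the same finiteness condition. On both $\cE$ and
$\cM$, let $\Theta$ multiply each monomial by its weight. It satisfies the Leibniz
rule.

The \textbf{order} of $\hbar^j\xi^\mu x^\alpha$ is $|\mu|-j$. We need two subrings
of $\cE$.
\begin{itemize}
\item $\cS=\bigcup_m\cS_m$, where $\cS_m$ consists of the series all of whose terms
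have order $\le m$. For $c\in\cS$ let $\ord c$ be the largest order of a term, with
$\ord0=-\infty$.
\item $\cD\subset\cS$, the subring of series that do not involve $\hbar$.
\end{itemize}
They are formal variants of the usual rings of microdifferential operators
\cite{Sch}, and they have the usual properties.

\begin{lemma}\label{lem:ore}
For $c,c'\in\cS$ we have
\[
\ord(cc')=\ord c+\ord c',\qquad \ord[c,c']\le\ord c+\ord c'-1,\qquad
\ord\Theta c\le\ord c.
\]
Both $\cS$ and $\cD$ are left Ore domains: given $r$ and $c\ne0$, there are $s\ne0$
and $t$ in the same ring with $sr=tc$.
\end{lemma}

\begin{proof}
The relation $[x_k,\xi^\mu]=\mu_k\xi^{\mu-e_k}$ lowers the order by one, so the
associated graded rings are commutative. Let $\mathcal O$ be the ring of Laurent
polynomials in $\xi_2/\xi_1,\dots,\xi_n/\xi_1$. A monomial of order $m$ has weight
$j+|\alpha|-m$. Therefore
\[
\gr\cS=\mathcal O[[x,\hbar\xi_1]][\xi_1^{\pm1}],\qquad
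\gr\cD=\mathcal O[[x]][\xi_1^{\pm1}].
\]
These are Noetherian domains. The first two assertions follow, and the third is
clear.

Elements of $\cS_{-m}$ have weight $\ge m$, so the order filtration is complete.
Given a left ideal, choose finitely many of its elements whose leading parts
generate its associated graded ideal. By successive approximation they generate
the ideal. Thus $\cS$ and $\cD$ are left Noetherian domains, and such rings are
left Ore \cite[Theorem 2.1.15]{MR}.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $0\ne b\in\cD$. The polynomials $f\in\C[\xi]$ of degree $\le d$ with $bf=0$ form
a space of dimension $O(d^{n-1})$.
\end{lemma}

\begin{proof}
The part of $b$ of lowest weight is a finite sum
$\sum_s\xi^sb_s(\xi_1x_1,\dots,\xi_nx_n)$, where the $b_s$ are polynomials and
$|s|$ is constant. Let $s$ be lexicographically largest with $b_s\ne0$. Order
exponents first by degree and then lexicographically. If $f\neq0$ has leading
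exponent $\gamma$, the coefficient of $\xi^{s+\gamma}$ in $bf$ is a nonzero multiple
of $b_s(\gamma)$. So the leading exponents of elements of the kernel are zeros of
$b_s$. There are $O(d^{n-1})$ such $\gamma\in\N^n$ with $|\gamma|\le d$.
\end{proof}

\section{Microlocal Description of the Energy Shifts}\label{sec:shifts}

Throughout this section $(H,U)$ is straight.

\subsection{Moments}

For $R\in\cP$ let $R(\Delta)$ be the operator obtained by substituting
$\partial_{x_k}^2+\partial_{p_k}^2$ for $\xi_k^2$. The functionals
$F\mapsto R(\Delta)F|_{x=p=0}$ are torus invariant, and they separate the elements
of $\C[[I,\hbar]]$. So the map $\Pi$ carries the same information as the functionals
\[
\lambda_R(F)=R(\Delta)UF\big|_{x=p=0}=R(\Delta)\Pi F\big|_{x=p=0}\in\C[[\hbar]].
\]
We collect their values in the \textbf{moments}
\[
m_\beta(R)=\lambda_R(p^\beta\ex)
=\sum_{\gamma\in\N^n}\frac{\xi^\gamma}{\gamma!}\,\lambda_R(p^\beta x^\gamma),
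\qquad\beta\in\N^n.
\]

Let $R$ be homogeneous of degree $e$ in $\xi$. The component of $U$ that raises
weight by $l\ge0$ is a differential operator of finite order with polynomial
coefficients. It contributes to $m_\beta(R)$ a polynomial in $(\hbar,\xi)$ of weight
$|\beta|-e+l$. This has three consequences.
\begin{itemize}
\item $m_\beta(R)$ lies in $\cM$ and has weight $\ge|\beta|-e$.
\item The coefficient of each power of $\hbar$ in $m_\beta(R)$ is a polynomial in
$\xi$.
\item The part of $m_0(R)$ of weight $-e$ is $R$.
\end{itemize}

Let $T=\sum_\delta T_\delta p^\delta$ be a series in the commuting variables
$\hbar,\xi^{\pm1},x,p$ with finitely many terms below any given weight. Read each
$T_\delta$ as an element of $\cE$, with $\xi$ to the left of $x$. Since
$x_k\ex=\partial_{\xi_k}\ex$, we have
\begin{equation}\label{eq:rule}
\lambda_R(T\ex)=\sum_\delta T_\delta\,m_\delta(R).
\end{equation}
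We will apply this to commutators. Put $\eta=i\hbar\xi/2$, which has weight $1$ and
order $0$. Formula \eqref{eq:moyal} gives
\begin{multline}\label{eq:comm}
\ad_F(p^\beta\ex)=\frac i\hbar\sum_{\gamma\le\beta}\binom\beta\gamma
\Big(\frac{i\hbar}2\Big)^{|\gamma|}\\
\times\Big[(\partial_x^\gamma F)(x,p-\eta,\hbar)
-(-1)^{|\gamma|}(\partial_x^\gamma F)(x,p+\eta,\hbar)\Big]p^{\beta-\gamma}\ex.
\end{multline}
For $\gamma=0$ the bracket is divisible by $\hbar$, so no negative power of $\hbar$
occurs. In the summand indexed by $\gamma$, the coefficient of each $p^\delta\ex$
lies in $\cS_{1-|\gamma|}$.

\subsection{The hypervirial relations}

\begin{proposition}\label{prop:moments}
There are operators $M_\beta\in\cS$ of weight $\ge|\beta|$, with $M_0=1$ and
$M_\beta\in\cS_{-1}$ for $\beta\ne0$, such that
\[
m_\beta(R)=M_\beta\,m_0(R)\qquad\text{for all }R\in\cP.
\]
\end{proposition}

\begin{proof}
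The series $J_k=U^{-1}I_k$ is even in $p$, and $J_k-I_k$ has weight $\ge3$. Also
$\Pi\circ\ad_{J_k}=\Av\circ\ad_{I_k}\circ\,U=0$.

For each $\beta\ne0$ choose $k$ with $\beta_k>0$, and define $T_{\beta\delta}$ by
\[
\xi_k^{-1}\ad_{J_k}(p^{\beta-e_k}\ex)
=\Big(p^\beta-\sum_\delta T_{\beta\delta}\,p^\delta\Big)\ex.
\]
By \eqref{eq:rule},
\begin{equation}\label{eq:system}
m_\beta(R)=\sum_\delta T_{\beta\delta}\,m_\delta(R)\qquad(\beta\ne0).
\end{equation}
By \eqref{eq:comm}, $T_{\beta\delta}\in\cS_0$. The summand $\gamma=0$ of
\eqref{eq:comm} vanishes at $p=0$, because $J_k$ is even in $p$. Hence
$T_{\beta0}\in\cS_{-1}$.

Define the \emph{excess} of a term of $T_{\beta\delta}$ to be its weight plus
$|\delta|-|\beta|$. For given $\beta$, only finitely many terms have excess below a
given bound, counting all $\delta$ together. The part $I_k$ of $J_k$ produces
$p^\beta$ and the term $(\beta_k-1)\xi_k^{-1}x_k$ of $T_{\beta,\beta-2e_k}$, which
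has excess $0$. All other terms come from $J_k-I_k$ and have excess $\ge1$. In
particular, a term of excess $0$ has $|\delta|<|\beta|$.

Consider chains of terms taken from
$T_{\beta\delta_1},T_{\delta_1\delta_2},\dots$ in succession. For given $\beta$ and
$d$, only finitely many chains have total excess $\le d$. This follows by induction
on $d$ and, for fixed $d$, on $|\beta|$. Therefore the sum
\[
M_\beta=\sum_{l\ge0}\ \sum_{\delta_1,\dots,\delta_l\ne0}
T_{\beta\delta_1}T_{\delta_1\delta_2}\cdots T_{\delta_l0},
\]
whose term with $l=0$ is $T_{\beta0}$, converges to an element of $\cS_{-1}$ of
weight $\ge|\beta|$.

Let $R$ be homogeneous of degree $e$, and substitute \eqref{eq:system} into itself
$l$ times. The terms that end in $m_0(R)$ give a partial sum of $M_\beta m_0(R)$.
Each remaining term has weight at least $|\beta|-e$ plus the total excess of a chain
of length $l+1$. This bound tends to infinity with $l$.
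\end{proof}

\subsection{The scaling equation}

\begin{proposition}\label{prop:rho}
There are $\kappa\in\cS_1$ and $0\ne\rho=\sum_j\hbar^j\rho_j\in\cE$, with all
$\rho_j\in\cD$, such that
\begin{gather}
m_0(R)=\rho R\qquad\text{for all }R\in\cP,\label{eq:m0}\\
\Theta\rho=\kappa\rho,\qquad
\kappa\equiv-\frac{2i}{\hbar}K_0(x,\eta)\pmod{\cS_0}.\label{eq:kappa}
\end{gather}
\end{proposition}

\begin{proof}
Write $\ad_K\ex=\sum_\delta Q_\delta p^\delta\ex$. By \eqref{eq:comm}, $Q_\delta$ lies
in $\cS_1$ and has weight $\ge1-|\delta|$. The series $\sum Q_\delta p^\delta$ has
finitely many terms in each weight. Since $K$ is odd in $p$, we have
$Q_0=-\frac{2i}\hbar K(x,\eta,\hbar)$. Put
\[
\kappa=\sum_\delta Q_\delta M_\delta.
\]
By Proposition \ref{prop:moments} this converges, has weight $\ge1$, and satisfies
the congruence in \eqref{eq:kappa}.

Let $R$ be homogeneous of degree $e$. By \eqref{eq:K},
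\[
\lambda_R(\sN F+\ad_KF)=R(\Delta)\,\sN\,UF\big|_{x=p=0}
=(e+2\hbar\partial_\hbar)\lambda_R(F).
\]
Take $F=\ex$. On $\cM$ we have $\Theta=2\hbar\partial_\hbar-\xi\cdot\partial_\xi$, so
\eqref{eq:rule} and Proposition \ref{prop:moments} give
\begin{equation}\label{eq:scaling}
(\Theta+e)\,m_0(R)=\kappa\,m_0(R).
\end{equation}
Denote components of weight $d$ by a subscript $(d)$, and define $\rho$ by
\[
\rho_{(0)}=1,\qquad
\rho_{(d)}=\frac1d\sum_{l=1}^d\kappa_{(l)}\rho_{(d-l)}\quad(d\ge1).
\]
Then $\Theta\rho=\kappa\rho$, so $\rho R$ also solves \eqref{eq:scaling}. A solution
of weight $\ge-e$ is determined by its part of weight $-e$, because $\kappa$ raises
weight. That part is $R$ for both solutions. This proves \eqref{eq:m0}.

It remains to bound the order of $\rho_j$, and here we use straightness. The terms
$\hbar^j\xi^\mu x^\alpha$ of $\kappa$ of order $\le0$ have $|\mu|\le j$. Those of
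order $1$ come from $\hbar^{-1}K_0(x,\eta)$, so they have $|\mu|=j+1$ and $j\ge2$. In
both cases $|\mu|\le2j$. This inequality is preserved under products, so it holds for
every term of $\rho$. Hence $\rho_j\in\cD$.
\end{proof}

Every term of $\hbar^{-1}K_0(x,\eta)$ has order exactly $1$. So the class of $\kappa$
modulo $\cS_0$ determines $K_0$.

\section{Comparison of Two Hamiltonians}\label{sec:compare}

\subsubsection*{Independence of solutions}

\begin{lemma}\label{lem:indep}
Let $y_0,\dots,y_l\in\cE$ be nonzero and satisfy $\Theta y_k=\kappa_ky_k$ with
$\kappa_k\in\cS_1$. Suppose that
\begin{equation}\label{eq:relation}
c_0y_0=\sum_{k=1}^lc_ky_k,\qquad c_k\in\cS,\quad c_0\ne0.
\end{equation}
Then $\kappa_k-\kappa_0\in\cS_0$ for some $k\ge1$.
\end{lemma}

\begin{proof}
Among all relations \eqref{eq:relation} choose one with the fewest nonzero terms, and
discard the $y_k$ that do not occur in it. Then $l\ge1$, as $\cE$ is a domain.
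Moreover $y_1,\dots,y_l$ are left linearly independent over $\cS$. Otherwise the Ore
condition would let us eliminate one of them, after multiplying \eqref{eq:relation}
on the left by a nonzero element.

Put $r_k=\Theta c_k+[c_k,\kappa_0]$. By Lemma \ref{lem:ore}, $\ord r_k\le\ord c_k$.
Applying $\Theta-\kappa_0$ to \eqref{eq:relation} gives
\[
r_0y_0=\sum_{k=1}^l\big(r_k+c_k(\kappa_k-\kappa_0)\big)y_k.
\]
Choose $s\ne0$ and $t$ with $sr_0=tc_0$. Then $\ord t\le\ord s$. Compare $s$ times the
last relation with $t$ times \eqref{eq:relation}. By independence,
\[
sc_1(\kappa_1-\kappa_0)=tc_1-sr_1.
\]
The right side has order $\le\ord s+\ord c_1$. Hence $\ord(\kappa_1-\kappa_0)\le0$.
\end{proof}

\subsubsection*{A dimension count}

By a \textbf{row} we mean an element $A=\sum_j\hbar^jA_j\in\cE$ such that each $A_j$
lies in $\cD$ and maps $\cP$ into $\C[\xi]$. For $\bR=(R_0,\dots,R_J)\in\cP^{J+1}$ put
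\[
A\langle\bR\rangle=\sum_{j=0}^JA_jR_j\in\C[\xi].
\]
If $\bR\in\cP_d^{J+1}$, this polynomial has degree $\le d+C$, where $C\ge0$ is any
bound for the orders of $A_0,\dots,A_J$.

A row is \textbf{pure} if all its values $A\langle\bR\rangle$ transform by one and the
same character of $G$. For a row $A$ and a character $\chi$, put
\[
A_\chi=2^{-n}\sum_{\sigma\in G}\chi(\sigma)A^\sigma.
\]
The elements of $\cP$ are $G$-invariant, so $A_\chi\langle\bR\rangle$ is the
$\chi$-component of $A\langle\bR\rangle$. Thus $A_\chi$ is a pure row, and
$A=\sum_\chi A_\chi$.

The \textbf{rank} of a finite set of rows is the largest number of them that are left
linearly independent over $\cD$. By Lemma \ref{lem:ore}, this is the rank of the matrix
with entries $A_j$ over the skew field of fractions of $\cD$.

\begin{lemma}\label{lem:count}
Let $\cA$ be a finite set of pure rows of rank $r$. For every sufficiently large fixed
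$J$, the image of the linear map
\[
\cP_d^{J+1}\to\C[\xi]^{\cA},\qquad
\bR\mapsto\big(A\langle\bR\rangle\big)_{A\in\cA},
\]
has dimension $r\,\nu(d)+O(d^{n-1})$ as $d\to\infty$.
\end{lemma}

\begin{proof}
Choose independent rows $A^1,\dots,A^r\in\cA$.

For the upper bound, note that each $A^k$ takes values in the polynomials of degree
$\le d+C$ with one given character. They form a space of dimension
$\nu(d)+O(d^{n-1})$. Any other $A\in\cA$ satisfies $bA=\sum b_kA^k$, with
$b,b_k\in\cD$ and $b\ne0$. On the common kernel of $A^1,\dots,A^r$ its values are
therefore killed by $b$. By Lemma \ref{lem:kernel} they lie in a space of dimension
$O(d^{n-1})$.

For the lower bound, choose $j_1,\dots,j_r$ such that the square matrix $(A^k_{j_l})$
is invertible over the skew field, and let $J\ge\max j_l$. Clearing denominators in
its inverse, we find a matrix over $\cD$ whose product with $(A^k_{j_l})$, taken on
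the left, is diagonal with nonzero entries $b_1,\dots,b_r\in\cD$. Restrict the map to
those $\bR$ whose only nonzero entries are $R_{j_1},\dots,R_{j_r}$. This subspace has
dimension $r\,\nu(d)$. An element of the kernel satisfies $b_lR_{j_l}=0$ for all $l$.
So the kernel has dimension $O(d^{n-1})$, again by Lemma \ref{lem:kernel}.
\end{proof}

\subsubsection*{Common energy shifts}

A \textbf{family of perturbations} is a map $L:\C[[x]]\to\cV$ given by a finite sum
\[
Lf=\sum_lF_l\star f\star\tilde F_l,\qquad F_l,\tilde F_l\in\cV.
\]
By \eqref{eq:moyal} it is also a finite sum $Lf=\sum_\gamma\ell_\gamma\,\partial^\gamma f$
with $\ell_\gamma\in\cV$. The family $Lf=f$ describes changes of the potential.

\begin{theorem}\label{thm:formal}
Let $H,H'$ be inequivalent Hamiltonians with $B=B'$, and let $H$ be asymmetric. Let $L$
be a family of perturbations with $\Pi\circ L\ne0$. Then, for every $q$, the $d$-jets of
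the elements of
\[
\cT=\{f\in\C[[x]]:\ \Pi(Lf)\in\Pi'(\cV_q)\}
\]
form a space of dimension $O(d^{n-1})$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:straight} to both Hamiltonians. This leaves $B$, $B'$ and
$\Pi'(\cV_q)$ unchanged. It replaces $L$ by the family $\Phi L\Phi^{-1}$, and $\cT$ by its
image under a formal diffeomorphism. So we may assume that both Hamiltonians are straight.

\emph{Step 1: the rows.} By \eqref{eq:rule} and Propositions \ref{prop:moments} and
\ref{prop:rho}, there is $c\in\cS$ such that
\[
\lambda_R(L\ex)=c\rho R\qquad\text{for all }R\in\cP.
\]
We have $c\ne0$, because $\Pi\circ L\ne0$. In the same way,
\[
\lambda_R'(\hbar^lp^\beta\ex)=\hbar^lM_\beta'\rho'R.
\]
The operators $A=c\rho$ and $\hbar^lM_\beta'\rho'$ are rows. Let $\cA'$ be the finite set
of the pure components of the rows $\hbar^lM'_\beta\rho'$ with $l+|\beta|\le q$. Let $r$ be
its rank.

\emph{Step 2: adjoining the $2^n$ rows $A_\chi$ to $\cA'$ raises the rank to $r+2^n$.}
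Suppose not. Then a nontrivial $\cD$-linear combination of the $A_\chi$ lies in the
$\cD$-span of $\cA'$. The character table of $G$ is invertible, so this is also a nontrivial
combination of the operators $A^\sigma=c^\sigma\rho^\sigma$. Hence, for some $\sigma\in G$,
\[
c_0\,\rho^\sigma=\sum_{\tau\ne\sigma}c_\tau\,\rho^\tau+\sum_{\tau\in G}c_\tau'\,(\rho')^\tau,
\]
with coefficients in $\cS$ and $c_0\ne0$. By Lemma \ref{lem:indep} and \eqref{eq:kappa},
either $K_0^\sigma=K_0^\tau$ for some $\tau\ne\sigma$, or $K_0^\sigma=(K_0')^\tau$ for some
$\tau$. Now apply Lemma \ref{lem:Kdetermines}. In the first case $H_0$ is invariant under
$\sigma\tau\ne1$, which contradicts asymmetry. In the second case $H$ and $H'$ are
equivalent, which is also excluded.

\emph{Step 3: counting.} Fix $J$ so large that Lemma \ref{lem:count} applies both to $\cA'$
and to the enlarged set. Let $Z_d\subset\cP_d^{J+1}$ be the common kernel of the rows in
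$\cA'$. Subtracting the two dimensions given by that lemma, we find that
\[
Y_d=\{A\langle\bR\rangle:\ \bR\in Z_d\}
\]
has dimension $2^n\nu(d)+O(d^{n-1})=d^n/n!+O(d^{n-1})$. It lies in the space of all
polynomials of degree $\le d+C$, whose dimension is also $d^n/n!+O(d^{n-1})$. So $Y_d$ has
codimension $O(d^{n-1})$ in that space.

\emph{Step 4: $Y_d$ annihilates $\cT$.} For $\bR\in Z_d$ define a linear form on
$\C[[I,\hbar]]$ by
\[
\Lambda(F)=\sum_{j=0}^J\Big(\text{coefficient of }\hbar^j\text{ in }
R_j(\Delta)F\big|_{x=p=0}\Big).
\]
It depends on finitely many coefficients of $F$. For $l+|\beta|\le q$ we have
\[
\Lambda\big(\Pi'(\hbar^lp^\beta\ex)\big)=(\hbar^lM'_\beta\rho')\langle\bR\rangle=0.
\]
Hence $\Lambda$ vanishes on $\Pi'(\cV_q)$. On the other hand,
$\Lambda(\Pi(L\ex))=A\langle\bR\rangle$. So for $f\in\cT$,
\[
0=\Lambda(\Pi(Lf))=\big(A\langle\bR\rangle\big)(\partial_x)f\,\big|_{x=0}.
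\]
Thus the $(d+C)$-jets of the elements of $\cT$ lie in the annihilator of $Y_d$. By Step 3
this annihilator has dimension $O(d^{n-1})$.
\end{proof}

\section{Return to the Spectral Problem}\label{sec:return}

\subsubsection*{From the spectrum to the normal form}

Let $o$ be a nondegenerate global minimum of $V$ with rationally independent frequencies
$\omega_1<\dots<\omega_n$. After a linear change of any chart centered at $o$, we have
$g^{kl}(0)=\omega_k\delta_{kl}$ and $V-V(o)=\frac12\sum\omega_kx_k^2+O(|x|^3)$. Put
$w=(\det g)^{1/4}$. The Taylor series of the Weyl symbol of $w(P_\hbar-V(o))w^{-1}$ is
\begin{equation}\label{eq:H}
H=\frac12\sum_{k,l}w^{-1}\star p_k\star(w^2g^{kl})\star p_l\star w^{-1}+V-V(o).
\end{equation}
It equals $\frac12\sum g^{kl}p_kp_l+V-V(o)$ plus $\hbar^2$ times a real series in $x$. So $H$
is a Hamiltonian and lies in $\cV_2$. Two such Hamiltonians are equivalent exactly when a
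formal diffeomorphism identifies the Taylor series of the pairs $(g,V-V(o))$. For a simple
well, $H$ is asymmetric.

We use two known results about wells.
\begin{itemize}
\item \textbf{Harmonic approximation} \cite{Sim,HS}. Suppose that all global minima $a$ of $V$
are nondegenerate, with frequencies $\omega_k^a$. Then $(E_j(\hbar)-\min V)/\hbar$ tends to the
$j$-th smallest element, counted with multiplicity, of the union of the families
\[
\Sigma^a=\Big(\sum_k\omega^a_k(\alpha_k+\tfrac12)\Big)_{\alpha\in\N^n}.
\]
\item \textbf{Spectral invariance of the normal form} \cite{GPU,CdV}. Suppose that the global
minimum is unique and nondegenerate, with rationally independent frequencies. Then the
functions $E_j(\hbar)$ modulo $O(\hbar^\infty)$ determine the normal form $B$ of \eqref{eq:H}.
\end{itemize}

\begin{lemma}\label{lem:competitor}
Let $(M',g',V')$ be a well isospectral to a simple well $(M,g,V)$. Then $\dim M'=n$ and
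$\min V'=\min V$. The minimum of $V'$ is attained at a single point, is nondegenerate, and has
the same frequencies as that of $V$. Consequently $B'=B$.
\end{lemma}

\begin{proof}
Take normal coordinates $y$ at a global minimum of $V'$, and use test functions
$\varphi(y/\sqrt\hbar)$ with $\varphi\in C_c^\infty$. They show that
$\limsup_{\hbar\to0}(E_j'(\hbar)-\min V')/\hbar$ is at most the $j$-th min-max value of
$-\frac12\Delta+\frac12\Hess V'(y,y)$. Since $E'_1\ge\min V'$, we get $E_1'\to\min V'$, and so
$\min V'=\min V$.

If the Hessian were degenerate, this model operator would have essential spectrum, and the
bound would be uniform in $j$. That contradicts the harmonic approximation for $(M,g,V)$. So
the global minima of $V'$ are nondegenerate. They form a compact set, hence a finite one.

The union of their families $\Sigma^a$ is therefore the family $\Sigma$ of the first well, with
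multiplicities. The growth of the counting functions gives $\dim M'=n$. Choose $a$ such that
$\Sigma^a$ contains the smallest element. Then $\sum\omega_k^a=\sum\omega_k$. Since
$\Sigma^a\subset\Sigma$, each $\omega^a_k$ equals $\omega\cdot v_k$ for a nonzero $v_k\in\N^n$.
Rational independence gives $v_1+\dots+v_n=(1,\dots,1)$, so the $v_k$ are the standard basis
vectors in some order. Thus $\Sigma^a=\Sigma$, and there is no other global minimum.
\end{proof}

\subsubsection*{Determination of the metric and the potential}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Form $H$ as in \eqref{eq:H}, starting from the chart of Definition \ref{def:generic}. By Lemma
\ref{lem:competitor}, the second well has a Hamiltonian $H'\in\cV_2$ with $B'=B$. By Lemma
\ref{lem:derivation}, every derivation $D$ of $\R$ satisfies
\begin{equation}\label{eq:tangent}
\Pi(DH)=DB=\Pi'(DH')\in\Pi'(\cV_2).
\end{equation}
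Suppose that $H$ and $H'$ are inequivalent. We show that both $t_V(d)$ and $t_g(d)$ are then
$O(d^{n-1})$, contrary to the hypothesis.

We recall a fact about fields of characteristic zero. Let $\Bbbk\subset\R$ be a subfield and
let $z_1,\dots,z_m\in\R$. As $D$ runs over the derivations of $\R$ that vanish on $\Bbbk$, the
vectors $(Dz_1,\dots,Dz_m)$ form a real vector space whose dimension is the transcendence degree
of $z_1,\dots,z_m$ over $\Bbbk$. Indeed, such a derivation can be prescribed freely on a
transcendence basis, and it extends uniquely to algebraic elements.

Below, $\Bbbk$ is the base field in the definition of $t_V$ or of $t_g$, enlarged by $V(o)$ and
by the entries of the linear change of chart. These are finitely many numbers, so they change
the transcendence degrees only by $O(1)$. A derivation vanishing on $\Bbbk$ commutes with the
linear change of chart.

\emph{The potential.} Take the field $\Bbbk$ belonging to $t_V$. If $D$ vanishes on $\Bbbk$, it
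kills the Taylor coefficients of $g$ and of $w$. So $DH=DV$. By \eqref{eq:tangent}, $DV$ lies in
the space $\cT$ of Theorem \ref{thm:formal} for $Lf=f$ and $q=2$. Here $\Pi(L1)=1\ne0$. The
$d$-jets of the series $DV$ span a space of dimension $t_V(d)-O(1)$. Hence $t_V(d)=O(d^{n-1})$.

\emph{The conformal factor.} Take the field $\Bbbk$ belonging to $t_g$. If $D$ vanishes on
$\Bbbk$, then $DV=0$ and $Dg=fg$, where $f=Dg_{11}/g_{11}$ in the original chart. Therefore
\[
D(w^{-1})=-\tfrac n4\,f\,w^{-1},\qquad D(w^2g^{kl})=\big(\tfrac n2-1\big)f\,w^2g^{kl}.
\]
By the Leibniz rule in \eqref{eq:H}, $DH=Lf$ for a family of perturbations $L$ that does not
depend on $D$. The symbol $L1$ is minus the first sum in \eqref{eq:H}. So $\Pi(L1)$ begins with
$-\frac12\sum\omega_kI_k$ and is nonzero. By \eqref{eq:tangent}, $f\in\cT$. The $d$-jets of these
series $f$ span a space of dimension $t_g(d)-O(1)$. Hence $t_g(d)=O(d^{n-1})$.

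This contradiction shows that $H$ and $H'$ are equivalent, which is the statement about Taylor
series.

\emph{The analytic case.} A formal isometry is linear in geodesic normal coordinates. So, if
both wells are analytic, there is an isometry between neighborhoods of $o$ and $o'$ that matches
the potentials. A local isometry between connected, simply connected, complete analytic
Riemannian manifolds extends to a global isometry \cite[Chapter VI, Section 6]{KN}. We may thus
identify the universal covers of $M$ and $M'$ with one manifold $\tilde M$. By analyticity, $V$
and $V'$ lift to the same function $\tilde V$.

Let $\Gamma$ be the group of all isometries of $\tilde M$ that preserve $\tilde V$. It contains
both deck groups. Each deck group acts transitively on the set of global minima of $\tilde V$,
because $V$ and $V'$ each have a single one. An element of $\Gamma$ that fixes a global minimum
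has the Taylor series of the identity there, since the first well is simple. Being an isometry,
it is the identity. So $\Gamma$ acts freely on the set of global minima, and both deck groups
equal $\Gamma$. Hence $(M,g,V)$ and $(M',g',V')$ are the same quotient of
$(\tilde M,\tilde V)$.
\end{proof}

\subsubsection*{Generic wells are residual}

\begin{proof}[Proof of Theorem \ref{thm:residual}]
We first give a criterion for the absence of symmetry. Suppose that the frequencies at $o$ are
distinct, and let $v_1,\dots,v_n$ be unit eigenvectors of the Hessian. Put
\[
\theta_k=\frac{d^3}{dt^3}V(\exp_o tv_k)\Big|_{t=0}.
\]
A formal symmetry of $(g,V)$ is linear in normal coordinates and sends $v_k$ to $\pm v_k$. If all
$\theta_k$ are nonzero, it is the identity. Having distinct frequencies and nonzero $\theta_k$ is
an open condition. Note also that an admissible space realizes every finite jet at every point.

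(i) The potentials with a unique, nondegenerate global minimum form an open set $\mathcal U$, on
which the minimum point $o(V)$ varies continuously. This set is dense: add a small positive
multiple of the squared Euclidean distance, in the given embedding, to one global minimum. A
sufficiently small perturbation with zero differential at $o(V)$ does not move $o(V)$. Such
perturbations vary freely any finite set of Taylor coefficients of order $\ge2$.

It follows that each integral relation among the frequencies defines a closed nowhere dense
subset of $\mathcal U$, and that the criterion above holds on a dense open subset. So simple
wells are residual.

Fix a chart from a countable atlas. Consider the open set of those $V\in\mathcal U$ for which
$o(V)$ lies in its domain, and translate the chart so that it is centered at $o(V)$. Let $y(V)$
be the family of Taylor coefficients of $g$, and $z(V)$ the family of Taylor coefficients of $V$
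of order $\ge2$. For a polynomial $F(y,z)$ with rational coefficients, consider
\[
\{V:\ F(y(V),z(V))=0,\quad F(y(V),\cdot)\not\equiv0\}.
\]
This set is locally closed. It has empty interior, because we can vary $z$ while keeping $y$
fixed. So it is nowhere dense. There are countably many such sets. Outside their union, the
numbers $z(V)$ are algebraically independent over $\Q(y(V))$, and
$t_V(d)\ge\binom{d+n}{n}-n-1$.

(ii) Now $o$ is fixed, and we fix a chart centered at $o$. The map sending a tensor to its
$d$-jet at $o$ is a continuous linear surjection, hence open. So the preimage of a closed nowhere
dense set of jets is nowhere dense.

Each integral relation among the frequencies is a closed nowhere dense condition on $g(o)$. If
$\mathsf C$ denotes the Christoffel symbols at $o$, then
\[
\theta_k=\partial^3V(v_k,v_k,v_k)-3\Hess V\big(\mathsf C(v_k,v_k),v_k\big).
\]
The symbols $\mathsf C$ can be varied freely with $g(o)$ fixed. So the criterion above holds on a
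dense open set, and simple wells are residual.

The field generated by the Taylor coefficients of $V$ is countable. Hence, for $g$ in a residual
set, the Taylor coefficients of the $g_{kl}$, $k\le l$, are algebraically independent over it.
Passing from the $g_{kl}$ to $g_{11}$ and the remaining ratios $g_{kl}/g_{11}$ is birational on
jets of each order. Therefore $t_g(d)=\binom{d+n}{n}$ for such $g$.
\end{proof}

\end{document}
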